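\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\bS}{\mathbf S}
\newcommand{\sk}{\mathsf k}

\title[The maximal dimension up to a polynomial factor]{The maximal dimension of an irreducible representation of the symmetric group, up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest dimension $d_N$ of an irreducible representation of $S_N$ up to a factor $N^{O(1)}$. If $te^t=\pi e^{2\gamma}\sqrt N$, then
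$$\log\frac{d_N}{\sqrt{N!}}=-\mathfrak d\sqrt N+\frac{t^4}{96\pi^4}+\mathfrak c_3t^3+\mathfrak c_2t^2+\frac{t\log t}{12\pi^2}+O(\log N),$$
with explicit constants $\mathfrak d,\mathfrak c_3,\mathfrak c_2$. This sharpens a theorem of Aggarwal--Elboim.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a partition $\lambda$ of $N$, write $\dim\lambda$ for the dimension of the corresponding irreducible representation of $S_N$, and put $d_N=\max_\lambda\dim\lambda$. The problem of estimating $d_N$ was posed by Bivins--Metropolis--Stein--Wells \cite{BMSW}; see \cite{PS} for its history. Vershik--Kerov \cite{VK} proved that $\log(\sqrt{N!}/d_N)$ has order $\sqrt N$ and asked whether the ratio converges. Aggarwal--Elboim \cite{AE} showed that it does:
\begin{equation}\label{eq:AE}
\log\frac{d_N}{\sqrt{N!}}=-\mathfrak d\sqrt N+O\Big(\frac{\sqrt N}{\log N}\Big).
\end{equation}
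Their constant $\mathfrak d$ is defined through a limit of finite optimization problems and is not evaluated. They speculated that the true error in \eqref{eq:AE} is closer to $O(1)$.

Here we evaluate $\mathfrak d$ and find every further term that is larger than $\log N$. Let $\gamma$ be Euler's constant and $\varphi$ Euler's function. Define $w_k,\omega_q,a_0,a_1$ by
\begin{gather*}
w_1=\log\pi,\qquad w_k=-\log(1-k^{-2})\quad(k\ge2),\qquad \omega_q=\sum_{i\ge1}\frac{(qi)^2w_{qi}-1}{i},\\
\frac{\zeta(1+s)}{\zeta(2+s)}=\frac6{\pi^2s}+a_0+a_1s+O(s^2).
\end{gather*}

\begin{thm}\label{thm:main}
For $N\ge2$, let $t>0$ solve $te^t=\pi e^{2\gamma}\sqrt N$. Then
\begin{equation}\label{eq:main}
\log\frac{d_N}{\sqrt{N!}}=-\mathfrak d\sqrt N+\frac{t^4}{96\pi^4}+\mathfrak c_3t^3+\mathfrak c_2t^2+\frac{t\log t}{12\pi^2}+O(\log N),
\end{equation}
where
\begin{align*}
\mathfrak d&=\sum_{k\ge1}w_k\Big(\frac{4k^2}{\pi^2}-\frac{2k}\pi\cot\frac\pi{2k}\Big)=0.7003\ldots,\qquad
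\mathfrak c_3=\frac{11}{144\pi^4}+\frac{a_0-1}{48\pi^2},\\
\mathfrak c_2&=\frac7{32\pi^4}+\frac1{16\pi^2}\Big(\frac{3a_0}2+3a_1-\frac5{12}-\frac{\zeta'(2)}{\zeta(2)}+2\sum_{q\ge2}\frac{\varphi(q)\omega_q}{q^2}\Big).
\end{align*}
\end{thm}

Since $t=\frac12\log N-\log\log N+O(1)$, the error in \eqref{eq:AE} is unbounded, and it begins with
$$\frac{\log^4N}{1536\pi^4}-\frac{\log^3N\,\log\log N}{192\pi^4}+O(\log^3N).$$
The full formula \eqref{eq:main} gives $d_N$ up to a factor $N^{O(1)}$. We do not determine this last factor.

The proof uses several classical ideas. The principle behind the value of $\mathfrak d$, that evenly spread configurations minimize a convex lattice interaction, is due to Hubbard \cite{Hu} and Pokrovsky--Uimin \cite{PU}. A formulation by block counts, close to ours, appears in Shi--Xue \cite{SX}. The locking of such gases at rational densities was found by Bak--Bruinsma \cite{BB} and Aubry \cite{Au}. In our case the derivative of the ground state energy is essentially Wilton's series \cite{Wi}, which has a logarithmic singularity at each rational; see \cite{BM}. These works treat a constant density. Our task is to find what each rational gains when the density varies slowly, and to show that the gains add up.

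\section{Preliminaries}

Throughout, $N$ is large and $\theta=\sqrt N$. We write $\|u\|$ for the distance from a real number $u$ to $\Z$, and set
$$B(u)=\{u\}(1-\{u\}),\qquad B_0=B-\tfrac16,\qquad B'(u)=1-2\{u\}.$$
We fix a smooth even $\beta:\mathbb R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$.

\subsection{Height functions and the hook length formula}
Let $f$ be the boundary of the rotated Young diagram of $\lambda$, with unit steps. The height function of $\lambda$ is $H(n)=(f(n)+n)/2$, $n\in\Z$. Its increments $p(n)=H(n+1)-H(n)$ lie in $\{0,1\}$. The cells of $\lambda$ correspond to the pairs $n<n'$ with $p(n)=1$ and $p(n')=0$, and the hook length of the cell is $n'-n$.

Let $\mathfrak l$ be the even function, linear between integers, with $\mathfrak l(n)=\log(n/\theta)$ for $n\ge1$ and $\mathfrak l(0)=-\log(2\pi\theta)$. For real increments define
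$$\Psi(H)=\sum_{n<n'}p(n)(1-p(n'))\,\mathfrak l(n'-n)+\frac{\mathfrak l(0)}2\sum_np(n)(1-p(n)).$$
This is invariant under translations of $H$. If $|\lambda|=N$, the hook length formula and Stirling's formula give
\begin{equation}\label{eq:hook}
\log\frac{\dim\lambda}{\sqrt{N!}}=-\frac12\big(2\Psi(H)+N\big)+O(\log N).
\end{equation}

\subsection{Expansion around the limit shape}
In these coordinates the Logan--Shepp and Vershik--Kerov curve \cite{LS,VK} is the function $F$ with $F(x)=x_+$ for $|x|\ge2\theta$ and $F'(x)=\frac12+\frac1\pi\arcsin\frac x{2\theta}$ otherwise. We use its area and its hook integral:
\begin{equation}\label{eq:LS}
\int(F-x_+)\,dx=N,\qquad \iint_{x<y}F'(x)(1-F'(y))\log\frac{y-x}\theta\,dx\,dy=-\frac N2.
\end{equation}
Fix a smooth $D(x)\asymp\theta^{1/3}+\big||x|-2\theta\big|$ with $|D^{(n)}|\lesssim D^{1-n}$, and let $L=1/F''$. For $|x|\le2\theta-\theta^{1/3}/2$,
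\begin{equation}\label{eq:F}
L\asymp\sqrt{\theta D},\qquad\min(F',1-F')\asymp D/L,\qquad|F^{(n)}|\lesssim D^{2-n}/L\quad(n\ge2).
\end{equation}
Let $V_0(x)=\operatorname{arccosh}(|x|/2\theta)$ for $|x|\ge2\theta$, and $V_0=0$ otherwise. The next lemma is a discrete version of the expansion in \cite{VK}.

\begin{lem}\label{lem:exp}
There is a function $V=V_0+O(1/D)$ with the following property. Let $H:\Z\to\mathbb R$ have increments bounded by $2$. Suppose $H(n)=0$ for $n\le-2N$, and $H(n)-n$ is a constant in $[0,1]$ for $n\ge2N$. Put $h(x)=H(\lfloor x\rfloor)-F(x)$ and $h^\circ(x)=h(x)-1_{x\ge2\theta}\lim_{j\to\infty} h(x+j)$, where $j\in\Z$. Then for every $\upsilon\in[0,1)$,
$$2\Psi(H)+N=\sum_{x\in\Z+\upsilon}\Big(\sum_{k\le N^3}w_k\big(h(x+k)-h(x)\big)^2+2V(x)h^\circ(x)\Big)+O(\log N).$$
\end{lem}

\begin{proof}
The function $\mathfrak e=\mathfrak l-\log(|\cdot|/\theta)$ is $O(s^{-2})$ at infinity, and $\int\mathfrak e=0$ by Stirling's formula. Set $V=\mathfrak l*F''$. The potential of the arcsine law gives $V=V_0+\mathfrak e*F''$, and $|\mathfrak e|*F''\lesssim1/D$.

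Expand the quadratic polynomial $\Psi$ at $F_\upsilon=F(\cdot+\upsilon)$. Let $\nu$ denote the increments of $h$ on $\Z+\upsilon$, placed at the midpoints. Then $\sum|\nu|\lesssim N$ and $|\sum\nu|\le1$. Comparing second differences, for $|s|\le N^3$ we have
$$\sum_{k\le N^3}w_k(k-|s|)_+=C_N-\mathfrak l(s)+|s|\log(1+N^{-3}),\qquad C_N=O(\log N).$$
Hence the quadratic term $-\frac12\sum\mathfrak l(s-s')\nu(s)\nu(s')$ equals $\frac12\sum_{k,x}w_k(h(x+k)-h(x))^2+O(\log N)$.

Let $\bar p(s)=F(s+\frac12)-F(s-\frac12)$, and let a prime on a sum mean that the term $j=0$ is halved. The linear term is $\sum\nu(s)A(s)$, where
$$A(s)={\sum_{j\ge0}}'\,\mathfrak l(j)\big(1-\bar p(s+j)-\bar p(s-j)\big).$$
The function $A$ is odd, it is $O(\log N)$-Lipschitz near $0$, and $A(x+\frac12)-A(x-\frac12)=-V(x)$. Summation by parts turns the linear term into $\sum Vh^\circ+O(\log N)$.

It remains to evaluate $\Psi(F_\upsilon)$. The function $F_\upsilon-F$ is monotone with values in $[0,1]$, so the expansion just obtained gives $\Psi(F_\upsilon)=\Psi(F_0)+O(\log N)$. We may therefore average over $\upsilon$. The function $\mathsf n(s)=\int F'(x)(1-F'(x+s))dx$ is $1$-Lipschitz and vanishes for $s\ge4\theta$. Thus
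$$\int_0^1\Psi(F_\upsilon)\,d\upsilon={\sum_{j\ge0}}'\,\mathfrak l(j)\int(1-|s|)_+\mathsf n(j+s)\,ds=\int_0^\infty\mathfrak l\,\mathsf n+O(\log N).$$
Finally $\int_0^\infty\mathfrak e\,\mathsf n=\int_0^\infty\mathfrak e\,(\mathsf n-\mathsf n(0))=O(\log N)$, and \eqref{eq:LS} applies.
\end{proof}

\subsection{Linearization}
The convex function $v^2+B(v)$ interpolates the squares of the integers. Its excess over the tangent at $u$ is
\begin{align}
g(v,u)&=(v-u)^2+B(v)-B(u)-B'(u)(v-u)\label{eq:g}\\
&=\big(v-\lfloor u\rfloor-\tfrac12\big)^2+B(v)-\tfrac14=2\sum_{j>u}(v-j)_++2\sum_{j\le u}(j-v)_+,\notag
\end{align}
where $j\in\Z$. If $\cN(u;r)=r\,\#\{j\in\Z:|j-u|\le r\}$, then
\begin{equation}\label{eq:gN}
g(v,u')\le4\cN(u;r)\qquad\text{whenever }|v-u|,|u'-u|\le r.
\end{equation}

A \emph{pair} is $(x,y)$ with $x$ real and $y=x+k$, $k\in\{1,\dots,N^3\}$. We write $z$ for its midpoint, $\Delta h=h(y)-h(x)$, and $\bS[\,\cdot\,]=\sum_kw_k\int(\cdot)\,dx$. Let $\chi=\beta(k/(c_0D(z)))$, with $c_0$ a small constant.

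To each pair with $\chi>0$ we attach a random point of tangency $\hat u$. Let $\varsigma$ be a symmetric random variable with a Schwartz density, such that $\varrho(s)=\E e^{2\pi is\varsigma}$ vanishes for $|s|\ge10^{-3}$. Put $\delta=\sqrt{k/L(z)}$. Let $\chi_1(z)\in[0,1]$ be smooth on the scale $\theta^{1/3}$, equal to $1$ for $|z|\le2\theta-2\theta^{1/3}$ and to $0$ for $|z|\ge2\theta-\theta^{1/3}$. With probability $\chi_1(z)$, set $\hat u=\Delta F+\delta\varsigma$. Otherwise set $\hat u=\frac12$ if $z<0$ and $\hat u=k-\frac12$ if $z>0$; in this case $g(\Delta F,\hat u)=0$.

Let $\av_k$ denote the moving average over a centered window of length $k$. Define
$$\psi_k(z)=\chi\,\E\big(2\lfloor\hat u\rfloor+1-2\Delta F\big),\qquad\Phi=\sum_kkw_k\av_k\psi_k,\qquad\Gamma(G)=\bS\big[\chi\,\E g(\Delta G,\hat u)\big].$$
For compactly supported $h$ we have $\bS[\psi_k\Delta h]=-\int\Phi'h$.

\begin{lem}\label{lem:lin}
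For every bounded $h$ and $G=F+h$,
$$\bS\big[\chi\big((\Delta h)^2+B(\Delta G)\big)\big]=2\mathfrak d\theta+\bS[\psi_k\Delta h]+\Gamma(G)+O(\log N),$$
provided $\Delta h$ has compact support for each $k$. Moreover, for each fixed $A$,
\begin{equation}\label{eq:smooth}
\bS\big[\chi\chi_1\,\E\cN(\Delta F;A\delta(1+|\varsigma|))\big]\lesssim\log N.
\end{equation}
\end{lem}

\begin{proof}
Write $u=\Delta F$. In \eqref{eq:smooth} the expectation is $O(\delta(1+\|u\|/\delta)^{-10})$, and $du\asymp\delta^2dz$. So each range $|u-j|\le\frac12$ with $0<j<k$ contributes $O(1)$ to the integral over $z$. The same holds for $j=0$, because $u/\delta\asymp(k\theta F'^3)^{1/2}$, and by symmetry for $j=k$. Since $\sum kw_k\lesssim\log N$, this proves \eqref{eq:smooth}.

By \eqref{eq:g},
$$(\Delta h)^2+B(\Delta G)=B(u)-g(u,\hat u)+(2\lfloor\hat u\rfloor+1-2u)\Delta h+g(\Delta G,\hat u).$$
The second term on the right is covered by \eqref{eq:gN} and \eqref{eq:smooth}. Two integrations by parts give
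$$\int B(kF')\,dz=2\pi\theta\int_0^1B(kp)\sin\pi p\,dp=2\theta\Big(\frac{4k^2}{\pi^2}-\frac{2k}\pi\cot\frac\pi{2k}\Big)=\frac{2\theta}3+O\Big(\frac\theta{k^2}\Big).$$
We compare $\int\chi B(u)dz$ with this integral.

Let $k\le\theta^{1/3}$. The region $D\le C\theta^{1/3}$ contributes $O(k)$ to both integrals. Elsewhere $\chi=1$ and $|u-kF'|\lesssim k^3/(LD)$, which integrates to $O(k)$.

Let $k>\theta^{1/3}$. The region $|z|\ge2\theta-Ck$ contributes $O(k)$. On the rest, two integrations by parts and \eqref{eq:F} give $\int B_0(u)dz=O(k+\theta k^{-2}\log N)$. Summing these errors against $w_k$ gives $O(\log N)$.
\end{proof}

\subsection{Proof outline}
By Lemmas \ref{lem:exp} and \ref{lem:lin}, we must minimize $\Gamma(F+h)-\int\Phi'h$. The force $\Phi'$ is singular at every point where $F'$ is a fraction $a/q$ with $R=\sqrt{L/q^3}$ large. Near such a point it pays to let the height function follow a line of slope $a/q$ exactly, which creates a facet.

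After rescaling lengths by $\sqrt{L/q}$ and heights by $1/q$, all fractions lead to the same problem: to approximate a parabola by an integer valued function on the real line. In Section \ref{sec:local} we solve it up to $O(1)$, and the gain has order $\log^3R$. In Section \ref{sec:force} we split $\Phi$ into one term per fraction. In Section \ref{sec:global} we show that the gains, weighted by $q^{-2}$, add up with an average error $O(q^{-2})$ per fraction. These errors sum to $O(\log N)$.

\subsection{Policy on constants}
The constants $C,c$, and those implicit in $O$, $\lesssim$ and $\asymp$, do not depend on $N$ or on the fraction considered. We fix, in this order, small constants $c_0$, $c_1$, $\epsilon$ and a large constant $R_0$. Where a constant has to be beaten by the choice of one of these parameters, it does not depend on that parameter. In a bound containing an unspecified exponent $A$, the exponent is arbitrary.

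\section{Local optimizers}\label{sec:local}

Let $R\ge R_0$ and $Z\asymp R$. In this section $t$ denotes the solution of $te^t=Z^2$. Set
$$\Lambda_x=\log\frac R{1+|x|},\quad\Lambda=\Lambda_0,\quad X=\Lambda^{100},\quad\kappa=\Lambda^{-1000},\quad R_1=\epsilon R,\quad m_0=\log(\kappa Z),\quad b=\frac{\sqrt t}\pi.$$
Here pairs $(x,y)$ are arbitrary in $[-R_1,R_1]^2$, with $k=|x-y|$ and $\rho=\max(1,|x|,|y|)$. Let $\cA$ consist of the pairs with
$$k>\kappa\ \text{ if }\min(|x|,|y|)\le X,\qquad k>\rho\Lambda_\rho^{-20}\ \text{ otherwise}.$$
Thus $k\ge\rho\Lambda_\rho^{-C}$ on $\cA$. We write $\cA_x=\{y:(x,y)\in\cA\}$, and $\iint_\cA$ means integration over $x<y$ against $dx\,dy/k^2$.

The data are two functions on $[-R_1,R_1]$. The first, $Q$, satisfies $\frac12\le Q''\le2$ and equals $x^2/2$ for $|x|\le R^{1/10}$. The second, $f$, satisfies $\int f=-2m_0$ and
\begin{equation}\label{eq:f}
f(x)=\begin{cases}\displaystyle\int_{|v|>\kappa}B'(xv+v^2/2)\frac{dv}{v^2}+O(\Lambda^{-200}),&|x|\le X,\\[2mm]
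-|x|^{-1}\big(1+O(\Lambda_x^{-10})\big),&|x|>X.\end{cases}
\end{equation}
A symmetric weight $\varpi:\cA\to[0,1]$ is \emph{nearly full} if
\begin{equation}\label{eq:full}
\int_{\cA_x\cap[-K,K]}(1-\varpi)\,dy\le K(K/R)^{1/10}\qquad\text{whenever }\max(1,|x|)\le K\le R_1.
\end{equation}
For a function $s$ to be chosen, define
\begin{gather*}
\cJ_\varpi(U)=\iint_\cA\varpi\,g(\Delta U,\Delta Q)-\int f\,(U-Q)-m_0\int s'U,\\
P(t)=\frac{t^3}{24\pi^2}+\frac{3t^2}{16\pi^2}+\Big(\frac1{4\pi^2}+\frac18\Big)t+\frac{\log t}{12}.
\end{gather*}

\begin{prop}\label{prop:local}
There are functions $s$ and $U_*$, independent of $f$, with the following properties. We have $|s|\le1$, $s=\sgn$ outside $[-b,b]$, and $|s^{(n)}|\lesssim\Lambda$ for $n\le3$. Moreover:
\begin{enumerate}
\item $\cJ_\varpi(U)\ge-P(t)-C$ for every nearly full $\varpi$ and every bounded integer valued $U$.
\item $\cJ_1(U_*)\le-P(t)+C$. The function $U_*$ is constant on $[-b,b]$, nonincreasing to its left and nondecreasing to its right. The function $u_*=U_*-Q$ vanishes for $|x|\ge R_1/2$ and satisfies
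\begin{equation}\label{eq:ustar}
|u_*|\lesssim\Lambda_x^2,\qquad|u_*-u_*(0)|\lesssim x^2,\qquad|u_*'|\lesssim\Lambda^2,\qquad|u_*'|\lesssim\Lambda_x^2/|x|\ \ (|x|\ge\Lambda),
\end{equation}
with constants independent of $\epsilon$.
\end{enumerate}
\end{prop}

\subsection{A reference function}
Let $m=t/2$, so that $b^2=2m/\pi^2$ and $Z=\pi be^m$. Parametrize the closed upper half-plane by $b\cosh(\tau+i\vartheta)$, with $\tau\ge0$ and $0\le\vartheta\le\pi$. On the real axis put
\begin{gather*}
G_1=\frac{b^2}2(\sinh\tau\cosh\tau-\tau)+\frac{\tau^2}{2\pi^2},\qquad h_1=\frac{(m-\tau)^2-me^{-2\tau}\cos2\vartheta}{2\pi^2},\qquad h_2=\big(\tfrac14-G_1\big)_+,\\
h=\beta(2x/R_1)(h_1+h_2),\qquad G=Q+h.
\end{gather*}
One checks that $x^2/2+h_1-G_1$ is constant. So for $|x|\le R^{1/10}$ we have $G-G(0)=(G_1-\frac14)_+$. The shift $\frac14$ is the familiar phase shift at a turning point in the WKB method.

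The function $G$ is convex. It is constant on a facet $\Pi=[-b',b']$ with $b'-b\asymp b^{-1/3}$. Let $k_1=c(b'-b)$ with $c$ small, and let $d=d(x)=k_1+||x|-b'|$. For $x\notin\Pi$ with $|x|\le2X$,
\begin{equation}\label{eq:G}
|G'|\asymp\sqrt{d(b+d)}\gtrsim1/k_1,\qquad|G^{(n+1)}|\lesssim|G'|d^{-n}.
\end{equation}
For $|x|\ge2b$ we have $|h^{(n)}|\lesssim\Lambda_x^2|x|^{-n}$.

We will often use the \emph{first derivative test}. Over an interval disjoint from $\Pi$, the integrals of $B'(G-a)$ and $B_0(G-a)$ are $O(1/\min|G'|)=O(k_1)$, uniformly in $a$. With $Q$ in place of $G$ they are $O(\min(1,1/\min|Q'|))$ over any interval. A monotone weight may be inserted at the cost of its maximum.

Let $\sigma(p)=p\big(1+\log\frac Z{2\pi p}\big)$.

\begin{lem}\label{lem:EM}
Let $x\notin\Pi$, $|x|\le X$, $d\ge Ck_1$ and $p=|G'(x)|$. Up to errors $O(k_1/d^2)$,
\begin{equation}\label{eq:EM}
\int_{\cA_x\setminus\Pi}\frac{B'(\Delta G)}{k^2}dy=-\frac{G''(x)}p,\qquad\frac12\int_{\cA_x\setminus\Pi}\frac{B_0(\Delta G)}{k^2}dy=\sigma(p)-m_0p-\frac1{6\kappa}.
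\end{equation}
The same holds for $Q$ when $1\le|x|\le X$, with $\Pi$ empty and errors $O(x^{-2})$. Furthermore, for $S\in\{G,Q\}$, integration over the pairs of $\cA$ with $|x|\le X<|y|$ gives
\begin{equation}\label{eq:cross}
\iint\frac{B'(\Delta S)}{k^2}=2\log\frac1{2\pi\kappa X}+O(X^{-1/2}),\qquad\iint\frac{B_0(\Delta S)}{k^2}=\frac13\log(\kappa X)+O(1).
\end{equation}
\end{lem}

\begin{proof}
Stirling's formula gives, for $0<a<1$,
$$\int_a^\infty\frac{B'(u)}udu=-\log2\pi a+2a,\qquad\int_a^\infty\frac{B_0(u)}{u^2}du=-\frac1{6a}-\log2\pi a+1+a.$$
Take $x>0$ and put $u=\Delta G$. Let $J$ be the interval around $x$ on which $|u|\le cpd$. The complement of $J$ contributes $O(k_1/d^2)$ by the first derivative test. On $J$, \eqref{eq:G} gives
$$\frac{dy}{k^2}=\Big(\frac p{u^2}+E(u)\Big)du,$$
where the size and total variation of $E$ are $O(1/(pd^2))$. So $E$ also contributes $O(k_1/d^2)$. The excluded range of $u$ has endpoints $\pm\kappa p+\kappa^2G''/2+O(\kappa^3p/d^2)$. Now \eqref{eq:EM} follows from the formulas above and the fact that $B'$ is odd. The proof for $Q$ is the same.

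In \eqref{eq:cross}, the pairs with $k\ge X^{-1/2}$ contribute $O(X^{-1/2})$, by the first derivative test in $y$. For the other pairs, $\Delta S=kS'(X)+O(k^2)$ and $S'(X)=X+O(\Lambda^2/X)$. Dropping $O(k^2)$ costs $O(1/X)$. For each $k$ the admissible $x$ have measure $2k$, and \eqref{eq:cross} follows.
\end{proof}

\subsection{Linearization at the reference function}
For $x<y$ define
$$v(x,y)=\begin{cases}\lfloor\Delta G\rfloor+\frac12&\text{if }x,y\notin\Pi,\\ \Delta G&\text{if $x$ or $y$ lies in $\Pi$ and }k>k_1,\\ \frac12s\big(\frac{x+y}2\big)&\text{if $x$ or $y$ lies in $\Pi$ and }k\le k_1.\end{cases}$$
Extend $v$ antisymmetrically, and let $v_0=\lfloor\Delta Q\rfloor+\frac12$. The function $\tilde g(n)=(n-v)^2+B(n)-\|v\|^2$ is convex and nonnegative on $\mathbb R$. Also $g(n,\Delta Q)-\tilde g(n)$ is affine in $n$, with slope $2(v-v_0)$. Therefore
\begin{gather}
\cJ_1(U)=\cJ_*+\iint_\cA\tilde g(\Delta U)+\int r\,(U-G),\label{eq:J}\\
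\cJ_*=\cJ_1(G)-\iint_\cA\tilde g(\Delta G),\qquad r(x)=-2\int_{\cA_x}\frac{v-v_0}{k^2}dy-f(x)-m_0s'(x).\notag
\end{gather}
Note that $\int r=0$. Let $\mathcal D$ be the family of the intervals $[\pm b'-K,\pm b'+K]$ with $K=2^jk_1\le b$, and $[-K,K]$ with $K=2^{-j}R_1\ge2b'$, where $j\ge0$.

\begin{lem}\label{lem:res}
One can choose $s$ as in Proposition \ref{prop:local} so that $r=\sum_{I\in\mathcal D}r_I$, where $r_I$ is supported on $I$, $\int r_I=0$, and $\sum_I|I|^{1/2}\|r_I\|_2\le C$.
\end{lem}

\begin{proof}
Let $\varepsilon(K)=(k_1/K)^{1/4}+\min(K/b,b/K)^{1/4}+\Lambda_K^{-5}$. Call a function \emph{small} if its $L^2$ norm on $\{K\le d\le2K\}$ is $O(\varepsilon(K)K^{-1/2})$ for every $K\ge k_1$. We write $\simeq$ for equality up to a small function. Set $\psi=2(v-\Delta G)$, so that
$$2(v-v_0)=2\Delta h+\psi-B'(\Delta Q).$$

{\bf Step 1: The quadratic part.}
Let $\mathsf Dh(x)=-2\,\mathrm{p.v.}\int_{\mathbb R}k^{-2}\Delta h\,dy$. This is $2\pi$ times the outer normal derivative of the harmonic extension of $h$. The extension of $2\pi^2h_1$ is
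\begin{equation}\label{eq:harm}
(m-\tau)^2-me^{-2\tau}\cos2\vartheta+\vartheta(\pi-\vartheta)-\frac8\pi\sum_{n\text{ odd}}\frac{e^{-n\tau}\sin n\vartheta}{n^3}.
\end{equation}
The function $h_2$ equals $\frac14$ on $[-b,b]$, vanishes off $\Pi$, and is $O(1/k_1)$-Lipschitz. The cutoff in the definition of $h$ changes $\mathsf Dh$ by $O(1/R)$. Differentiating \eqref{eq:harm}, we get
\begin{equation}\label{eq:Dh}
\mathsf Dh\simeq\begin{cases}2\pi\sqrt{(b^2-x^2)_+}+1/(2d),&x\in\Pi,\\-1/(2d),&x\notin\Pi,\ d\le b,\\-1/|x|,&x\notin\Pi,\ d>b.\end{cases}
\end{equation}
The flux of \eqref{eq:harm} through a level curve of $\tau$ gives
\begin{equation}\label{eq:flux}
\int_{-X}^X\mathsf Dh=2\log\frac Z{2\pi X}+O(X^{-1/2}).
\end{equation}

{\bf Step 2: The range $|x|\le X$.}
Here \eqref{eq:f} gives
\begin{equation}\label{eq:rin}
r=\mathsf Dh-\int_{\cA_x}\frac\psi{k^2}dy-m_0s'+r_0,\qquad\|r_0\|_2\lesssim\Lambda^{-150}.
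\end{equation}
Let $m_1=m_0+\log(k_1/\kappa)=m+\frac23\log b+O(1)$. Take the density $2\pi\sqrt{b^2-x^2}+b/(b^2-x^2)$ on $(-b,b)$, and cut it off smoothly within distance $k_1$ of $\pm b$. Its mass is $2m+\log(b/k_1)+O(1)=2m_1+O(1)$. Multiply it by $1+O(1/m)$ to make the mass $2m_1$, and provisionally let $m_1s'$ be the result.

Suppose $d\ge Ck_1$. If $x\notin\Pi$, then $r\simeq\mathsf Dh+G''/|G'|$ by \eqref{eq:EM}, and $G''/|G'|\simeq|x|/(x^2-b^2)$. If $x\in\Pi$, only $k\le k_1$ contributes to the integral in \eqref{eq:rin}. That integral equals $\log(k_1/\kappa)s'(x)+O(k_1\sup_{|y-x|\le k_1}|s''(y)|)$, so $r\simeq\mathsf Dh-m_1s'$. In both cases $r\simeq0$ by \eqref{eq:Dh}.

Suppose $d\le Ck_1$. For all $k\le k_1$ we then have $\psi=\sgn(y-x)s(\frac{x+y}2)-2\Delta G$. So every term of \eqref{eq:rin} is $O(1/k_1)$, apart from logarithmic singularities at $\pm b'$. Again $r\simeq0$.

{\bf Step 3: The range $|x|>X$.}
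Consider first the $y\in\cA_x$ with $k>\rho\Lambda_\rho^{-20}$. By the first derivative test, $\psi$ and $B'(\Delta Q)$ contribute $O(\Lambda_x^{40}/x^2)$. By Taylor's formula, $2\Delta h$ contributes $\mathsf Dh+O(\Lambda_x^{-10}/|x|)$ to $r$. Also $\mathsf Dh-f\simeq0$.

Other values of $y$ occur only when $|x|\le X(1+2\Lambda^{-20})$. There $\Delta G$ and $\Delta Q$ cross the integer $j\ne0$ at two values of $k$ whose reciprocals differ by $O(\Lambda^2/(X|j|))$. So these $y$ contribute $O(\Lambda^3/X)$, on a set of $x$ of measure $O(X\Lambda^{-20})$. Hence $r$ is small everywhere.

{\bf Step 4: Balancing the masses.}
The integrals $c_\pm$ of $r-r_0$ over $\{|x\mp b'|\le\sqrt{bk_1}\}$ are $O(1)$ and do not depend on $f$. Add to $m_1s'$ bumps of masses $c_\pm$ and width $k_1$, placed in $(-b,b)$ at distance $Ak_1$ from $\pm b$. Compensate by a bump of width $b/2$ at the origin. This changes $s$ by $O(1/m)$, and only where $1-|s|\gtrsim A^{3/2}/m$. So $|s|\le1$ still holds if $A$ is a large constant.

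The new $r$ is still small, and its integrals over $\{|x\mp b'|\le\sqrt{bk_1}\}$ are $O(\Lambda^{-50})$. Since $\psi$ is antisymmetric, \eqref{eq:rin}, \eqref{eq:flux} and \eqref{eq:cross} give
$$\int_{-X}^Xr=2\log\frac Z{2\pi X}-2\log\frac1{2\pi\kappa X}-2m_0+O(\Lambda^{-50})=O(\Lambda^{-50}).$$
Summing over the intermediate shells, we obtain $|\int_Ir|\lesssim\varepsilon(K)+\Lambda_K^{-4}$ for each $I\in\mathcal D$ of radius $K$.

Let $r_I$ be the restriction of $r$ to the part of $I$ outside its maximal proper subintervals $I'\in\mathcal D$. Add to it the mean of $r$ over each $I'$, placed on $I'$, and subtract the mean of $r$ over $I$. These pieces sum to $r$, and $|I|^{1/2}\|r_I\|_2\lesssim\varepsilon(K)+\Lambda_K^{-4}$, which is summable.
\end{proof}

\subsection{The local constant}

\begin{lem}\label{lem:value}
We have $\cJ_*=-P(t)+O(1)$.
\end{lem}

\begin{proof}
Let $[h]^2=\frac12\int h\,\mathsf Dh$, which is $\pi$ times the Dirichlet energy of the harmonic extension. Define
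$$\mathcal I(h)=[h]^2+\int\big(\sigma(|x+h'|)-\sigma(|x|)\big)dx.$$

{\bf Step 1: Reduction to $\mathcal I$.}
By \eqref{eq:g},
$$g(\Delta G,\Delta Q)=(\Delta h)^2+B_0(\Delta G)-B_0(\Delta Q)-B'(\Delta Q)\Delta h.$$
The bounds on $h$ give $\iint_\cA(\Delta h)^2=[h]^2+O(1)$. On the pairs with $|x|,|y|>X$, the other three terms contribute $O(1)$ by the first derivative test.

On the remaining pairs, combine the last term with $-\int fh-m_0\int s'G$. The coefficient of $h(x)$ for $|x|\le X$ cancels against $f$ by \eqref{eq:f}. For $|y|>X$ we may replace $h(y)$ by $h(X)$ in the double integral, at a cost $O(\Lambda^3/X)$ by the first derivative test in $x$. Using \eqref{eq:cross}, the total is, up to $O(1)$,
$$-2h(X)\log\frac1{2\pi\kappa X}+2\int_X^\infty\frac hx-2m_0h(0)=2\int_X^\infty\sigma'(x)h'+m_0\int_{-X}^X(|G'|-|x|).$$

For the $B_0$ terms, write the integral as $\frac12\int_{-X}^X\int_{\cA_x}$ plus half of the integral in \eqref{eq:cross}. The latter parts cancel between $G$ and $Q$ up to $O(1)$. Now apply \eqref{eq:EM}. In the excluded ranges ($d\le Ck_1$ for $G$, and $|x|\le1$ for $Q$), use $B(u)=|u|-u^2$ for $|u|\le1$. This shows that the second formula in \eqref{eq:EM} holds there with all of $\cA_x$ included, and with an error whose integral is $O(1)$.

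It remains to treat the pairs meeting $\Pi$, for $d\ge Ck_1$. If $x\notin\Pi$, the extra term $\frac12B_0(G(x)-G(0))\int_\Pi k^{-2}dy$ integrates to $O(1)$. If $x\in\Pi$, then
$$\frac12\int_{\cA_x}\frac{B_0(\Delta G)}{k^2}dy=-\frac1{6\kappa}+\frac1{12d}+O\Big(\frac1b+\frac{k_1}{d^2}\Big).$$
Altogether $\cJ_1(G)=\mathcal I(h)+\frac16\log(b/k_1)+O(1)$.

Finally, $\tilde g(\Delta G)$ vanishes unless exactly one point lies in $\Pi$ and $k>k_1$. It then equals $B(\Delta G)-\|\Delta G\|^2$, a periodic function of mean $\frac1{12}$. So $\iint_\cA\tilde g(\Delta G)=\frac16\log(b/k_1)+O(1)$, and $\cJ_*=\mathcal I(h)+O(1)$.

{\bf Step 2: Evaluation.}
In this step all equalities hold up to $O(1)$. We may replace the cutoff at scale $R_1$ by the replacement of $(m-\tau)^2$ with $(m-\tau)_+^2$ in $h_1$. Indeed, the change is bounded, $O(1/R)$-Lipschitz and supported on $|x|\gtrsim R$, where $|\mathsf Dh|\lesssim R/x^2$. Call the new function $\tilde h_1$.

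The harmonic extension of $2\pi^2\tilde h_1$ is $(m-\tau)_+^2-me^{-2\tau}\cos2\vartheta+E$, where $-\nabla^2E=2\cdot1_{\tau<m}$ and $E$ has zero boundary values. We have $\iint|\nabla E|^2=2m\int_0^\pi\vartheta(\pi-\vartheta)d\vartheta=\pi^3m/3$. The first two terms are orthogonal to each other, and $E$ is orthogonal to harmonic functions. Hence
$$[\tilde h_1]^2=\frac\pi{4\pi^4}\Big(\frac{4\pi m^3}3+\pi m^2-\frac{\pi^3m}3\Big)=\frac{m^3}{3\pi^2}+\frac{m^2}{4\pi^2}-\frac m{12}.$$

For $x>b$ we have $G_1'=p+\tau/(\pi^2p)$ with $p=b\sinh\tau$, and $\sigma'(p)=m-\tau-\log(1-e^{-2\tau})$. Expand to first order in $\tau/(\pi^2p)$, and integrate the term of order zero by parts. The integral in $\mathcal I(\tilde h_1)$ becomes
$$2\int_0^m\sigma'(b\sinh\tau)\Big(\frac\tau{\pi^2}-\frac{b^2}2(1+e^{-2\tau})\Big)d\tau=\frac{m^3}{3\pi^2}-\frac{2m}{\pi^2}\Big(\frac{m^2}2+\frac m2+\frac14+\frac{\pi^2}{12}\Big).$$
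Adding $h_2$ changes $\mathcal I$ by
$$\int h_2\,\mathsf D\tilde h_1+[h_2]^2-2\int_b^{b'}\sigma(G_1')=\frac m2+\frac18\log\frac b{k_1}-\frac{m_1}2=-\frac16\log b.$$
The three displays add up to $-P(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
(1) We have $|v-v_0|\lesssim\Lambda_x^2+\Lambda_y^2$, and $k\ge\rho\Lambda_\rho^{-C}$ on $\cA$. By \eqref{eq:full}, inserting $\varpi$ in \eqref{eq:J} changes $\cJ_*$ by $O(1)$. It changes $r$ by a function of mean zero that is $O(\Lambda_x^{-10}/(1+|x|))$. So the conclusion of Lemma \ref{lem:res} persists.

Let $\tilde\Gamma=\iint_\cA\varpi\,\tilde g(\Delta U)$, and note that $\tilde g(\Delta U)\ge\frac12(\Delta(U-G))^2-C$. If $x\in I\in\mathcal D$, then $y\in\cA_x$ and $\varpi\ge\frac12$ for at least three quarters of the $y\in I$. Comparing two points of $I$ through such a common $y$ shows that the variance of $U-G$ on $I$ is $O(1+\tilde\Gamma)$. Therefore
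$$\cJ_\varpi(U)\ge\cJ_*+\tilde\Gamma-C(1+\tilde\Gamma)^{1/2}\ge-P(t)-C.$$

(2) Let $c_n=\min(1,n/m)$, and let $a$ be uniform on $[-\frac12,\frac12]$. Define thresholds $y_n=n-\frac12+ac_n$ for $n\ge0$, and set
$$U_a=G(0)+\#\{n\ge1:y_n\le G-G(0)\},\qquad U_*=\E U_a.$$
Then $|U_*-G|\le1$, $|U_*'|\le m|G'|$, and $U_*=G$ for $|x|\ge Cb$. This gives \eqref{eq:ustar} and the monotonicity. Since $\|r\|_1\le C$ and $\tilde g$ is convex, by \eqref{eq:J} it suffices to show that $\iint_\cA\tilde g(\Delta U_a)\le C$. The integrand is bounded. Cut the complement of $\Pi$ into cells on which $G$ varies by $1$. By \eqref{eq:G}, $|G'|$ varies by a bounded factor on adjacent cells.

Let $x,y\notin\Pi$. Then $\tilde g(\Delta U_a)\ne0$ forces $|\Delta U_a-\Delta G|\ge1$. In that case the two values of $G-G(0)$ lie within $|c_i-c_j|$ of thresholds $y_i,y_j$ with $i\ne j$. Such pairs form a fraction $O(|c_i-c_j|^2)$ of the corresponding product of cells, and satisfy $|\Delta G|\gtrsim|i-j|$. So $|c_i-c_j|\lesssim\min(1,k/b)$, and one of the two points lies in $[-Cb,Cb]$. The total is at most $Cb\int_0^\infty\min(1,k/b)^2k^{-2}dk\le C$.

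Let $x\in\Pi$ and $y\notin\Pi$. If $k\le k_1$, the integrand vanishes. If $k>k_1$, it vanishes unless $\Delta U_a$ differs from the integer nearest to $\Delta G$. This happens on a fraction $O(\min(1,d/b))$ of the cell of $y$. The total is at most $C\int\min(1,d/b)\min(1/d,b/d^2)\,dy\le C$. Pairs inside $\Pi$ contribute nothing.
\end{proof}

\section{Decomposition of the force}\label{sec:force}

\subsection{One term for each fraction}
We use Poisson summation in the larger of two variables, as in Voronoi's and van der Corput's treatments of the divisor problem. Extend $W(k)=k^2w_k$ smoothly to $k\ge\frac12$, with $(W-1)^{(n)}=O(k^{-2-n})$. Fix a smooth $\eta$ with $\eta(s)+\eta(1/s)=1$ and $\eta=0$ on $[2,\infty)$.

For $|x|\le2\theta-3\theta^{1/3}$, the Fourier series of $B'$ gives
$$\Phi=\frac2\pi\sum_{k,m\ge1}\frac{W(k)}{km}\av_k\big[\chi\,\varrho(m\delta)\sin(2\pi m\Delta F)\big].$$
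Insert $1=\eta(k/m)+\eta(m/k)$. Apply Poisson summation in $m$ to the first part and in $k$ to the second. Write the dual variable as $k\alpha$ in the first part and as $m\alpha$ in the second, where $\alpha=a/q$ is in lowest terms. We obtain $\Phi=\sum_{\alpha\in\mathbb Q}\Phi_\alpha$, with
\begin{gather}
\Phi_\alpha=\sum_{k\in q\mathbb N}\int_0^\infty\eta(k/m)J\,dm+\sum_{m\in q\mathbb N}\int_0^\infty\eta(m/k)J\,dk,\label{eq:Phia}\\
J=\frac{2W(k)}{\pi km}\av_k\big[\chi\,\varrho(m\delta)\sin\big(2\pi m(\Delta F-k\alpha)\big)\big].\notag
\end{gather}

\begin{lem}\label{lem:osc}
At a point $|x|\le2\theta-3\theta^{1/3}$, put $p=F'-\alpha$, $\ell=\sqrt{L/q}$, $T=L/q^2$, $R=\ell/q$, $\rho=\max(\ell,L|p|)$ and $\rho_*=\min(\rho,D)$. Then $\Phi_\alpha$ vanishes unless $R\ge200$, and
\begin{equation}\label{eq:o1}
|\Phi_\alpha^{(n)}|\lesssim\frac{R^{5/3}}{q\rho_*\ell^{n-1}}(1+\rho/T)^{-A},\qquad n=1,2,3.
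\end{equation}
If $L|p|\ge c\ell$, then
\begin{align}
\Phi_\alpha'&=-\frac1{q\rho}+O\Big(\frac{\ell/\rho+\sqrt{\rho/T}}{q\rho_*}\Big)&&\text{for }\rho\le T,\label{eq:o2}\\
|\Phi_\alpha|+\rho_*|\Phi_\alpha'|&\lesssim q^{-1}(\rho/T)^{-A}&&\text{for }\rho\ge cT.\label{eq:o3}
\end{align}
\end{lem}

\begin{proof}
In \eqref{eq:Phia} we have $k,m\ge q/2$ and $m^2k\le10^{-6}L(z)$, which gives the first claim. Split \eqref{eq:Phia} smoothly into dyadic pieces $k\asymp K$, $m\asymp M$. Each piece has total weight $O(1/q)$. Put $Y=KM\rho/L$, so that $Y\gtrsim\rho/T$ and $K,M\lesssim Y\ell^2/\rho$. Note also that $\rho_*\gtrsim\ell\gtrsim L^{1/3}$.

{\bf Step 1: Pieces with $K\le c\rho$.}
Measure derivatives with the operators $k\partial_k$, $m\partial_m$ and $\rho_*\partial_x$. By \eqref{eq:F}, the phase $m(\Delta F-k\alpha)$ is $kmp+O(YK/\rho)$, and $\chi\varrho=1+O(K/D+M\sqrt{K/L})$. The same bounds hold for all derivatives of these errors. If $L|p|\ge c\ell$, repeated integration by parts in the continuous variable bounds the $n$th derivative of the piece by
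\begin{equation}\label{eq:piece}
Cq^{-1}\rho_*^{-n}\,Y(1+Y)^{-A}.
\end{equation}
If $L|p|<c\ell$, we use the trivial bound $Cq^{-1}\ell^{-n}Y(1+Y)^{n-1}$ together with $Y\lesssim R^{1/2}$. In both cases these pieces satisfy \eqref{eq:o1}, and in the first case also \eqref{eq:o3}.

{\bf Step 2: Pieces with $K>c\rho$.}
These occur only if $\rho\lesssim T$. The derivative of $\av_k$ is the difference of the two endpoint values, divided by $k$. At the endpoints the phase has second derivative in $k$ of size $M/L$. Van der Corput's second derivative test therefore bounds the first derivative of the piece by $Cq^{-1}K^{-2}\sqrt{L/M}$. For the pieces in which $k$ is discrete we have $K\lesssim M$, hence $K^2\lesssim L/M$, and the same bound holds trivially.

Each further derivative costs a factor $KM/L+1/K\lesssim\sqrt{K/L}$. Summing, these pieces contribute $O(\ell/(q\rho^2))$ to $\Phi_\alpha'$ and satisfy \eqref{eq:o1}. When $\rho\ge cT$ there are only $O(1)$ of them, so \eqref{eq:o3} holds as well.

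{\bf Step 3: The main term.}
Let $\Phi^\flat$ be \eqref{eq:Phia} with phase $kmp$ and with $\chi\varrho$ replaced by $1$. All its pieces obey \eqref{eq:piece}. By Step 1, a piece of $\Phi^\flat$ differs from the corresponding piece of Step 1 (taken to be zero if $K>c\rho$) by at most \eqref{eq:piece} times
$$K/\rho_*+M\sqrt{K/L}=K/\rho_*+\sqrt{YM/\rho}.$$
For fixed $Y$ these factors have sum $O(Y\ell/\rho)$. Thus $\Phi_\alpha'=\partial_x\Phi^\flat+O(\ell/(q\rho\rho_*))$.

Suppose $y=q^2p\in(0,1]$; the case $p<0$ is symmetric. With $W=1$, each half of $\Phi^\flat$ equals
$$\frac1q\sum_{i\ge1}\frac{\Theta(i^2y)}i,\qquad\Theta(y)=\frac2\pi\int_0^\infty\eta(1/s)\sin(2\pi sy)\frac{ds}s.$$
The function $\Theta$ is smooth and rapidly decreasing on $[0,\infty)$, with $\Theta(0+)=1$. A Riemann sum of mesh $\sqrt y$ gives $y\partial_y\sum_i\Theta(i^2y)/i=-\frac12+O(\sqrt y)$.

In the first half, $W-1$ changes this by $O(\sum_ii^{-3}\min(1,i^2y))=O(\sqrt y)$. In the second half it does so by \eqref{eq:piece}, because $1/K\lesssim\sqrt{p/Y}$ there. This proves \eqref{eq:o2}.
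\end{proof}

\subsection{Local coordinates}
For $\alpha=a/q\in(0,1)$, let $x_\alpha=-2\theta\cos\pi\alpha$, so that $F'(x_\alpha)=\alpha$. From now on $L=2\pi\theta\sin\pi\alpha$, $\ell$, $R$ and $T=R\ell$ denote the values at $x_\alpha$, and primes refer to a second fraction $\alpha'$. Let $\mathcal F=\{\alpha:R\ge100\}$. We call $\alpha$ \emph{active} if $R\ge R_0$.

Since $|\alpha-\alpha'|\ge1/(qq')$, distinct fractions satisfy
\begin{equation}\label{eq:sep}
|x_\alpha-x_{\alpha'}|\gtrsim\sqrt{TT'}.
\end{equation}
If $\alpha'\in\mathcal F$ and $L'\asymp L$, the right side is $\gtrsim\ell R^{1/3}$. For $\alpha\in\mathcal F$ we have $D(x_\alpha)\gtrsim\max(qT,\sqrt\theta)$. We also have $\sum_{\mathcal F}q^{-2}\lesssim\log N$.

The local coordinate at $\alpha$ is $\xi=(x-x_\alpha)/\ell$, and we write $\sk=k/\ell$. Put
$$\hat Q(\xi)=q\big(F(x)-F(x_\alpha)-\alpha(x-x_\alpha)\big),\qquad\beta_\alpha(x)=\beta\Big(\frac{x-x_\alpha}{c_1D(x_\alpha)}\Big),\qquad\phi(\xi)=q\beta_\alpha(x)\Phi_\alpha(x).$$
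For active $\alpha$ we use the notation of Section \ref{sec:local}. We let $Q$ interpolate smoothly between $\xi^2/2$ on $|\xi|\le R^{1/10}$ and $\hat Q$ on $|\xi|\ge2R^{1/10}$. Then $Q=\hat Q+O(R^{-1/2})$.

The distances $k=qi$ with $\sk=i/R\le\kappa$ need separate treatment. As functions of the midpoint, in local coordinates, define
\begin{gather*}
s_i=\E\sgn(\Delta F-k\alpha+\delta\varsigma),\qquad\tilde s_i=\sgn+\beta(\xi/2X)(s_i-\sgn),\\
\mathsf c_i=(1-\sk^2)\frac{W(k)}i,\qquad\mu=\sum_{i\le\kappa R}\mathsf c_i\av_{\sk}\tilde s_i',\qquad m_0=\sum_{i\le\kappa R}\mathsf c_i.
\end{gather*}
The parameter of Section \ref{sec:local} is then
\begin{equation}\label{eq:Z}
Z=e^{m_0}/\kappa=Re^{\gamma+\omega_q}(1+O(\kappa)),
\end{equation}
and we write $t_\alpha$ for the corresponding value of $t$.

For $|\xi|\le3X$, the ratio $(\Delta F-k\alpha)/\delta$ is $\sqrt i$ times a function within $O(X^2/R)$ of $\xi$ in $C^3$. Consequently $\int\mu=2m_0$, and
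\begin{equation}\label{eq:mu}
\|\mu\|_1\lesssim\Lambda,\qquad\int\xi^2|\mu|\lesssim1,\qquad|\mu|\lesssim|\xi|^{-A}\ \ (|\xi|\ge1),\qquad|\mu^{(n)}|\lesssim R^{3/2}\ \ (n\le2).
\end{equation}

\begin{lem}\label{lem:force}
We have $\big|\big(\Phi-\sum_{\mathcal F}\beta_\alpha\Phi_\alpha\big)'\big|\lesssim1/D$ on $\mathbb R$. For $\alpha\in\mathcal F$ we can write
$$\phi'=f+\mu+f_{\rm top},\qquad\int f_{\rm top}=0,\qquad|f_{\rm top}|\lesssim R^{-1}(1+|\xi|/R)^{-20}.$$
Here $f=\mu=0$ if $\alpha$ is not active. If $\alpha$ is active, then $f$ is supported on $[-R_1,R_1]$, has integral $-2m_0$, and satisfies \eqref{eq:f}.
\end{lem}

\begin{proof}
{\bf Step 1: The remainder.}
Let $|x|\le2\theta-3\theta^{1/3}$. For $\alpha\in\{0,1\}$ we have $L|F'-\alpha|\gtrsim D$ at $x$, so Lemma \ref{lem:osc} gives $|\Phi_\alpha'|\lesssim1/D$. All other terms of the remainder live where $|F'-\alpha|\gtrsim\max(1/q,D(x)/L(x))$. By \eqref{eq:o3} they contribute at most $CD^{-1}\sum(q^2|F'-\alpha|)^{-A}\lesssim1/D$.

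Let $x\le-2\theta+3\theta^{1/3}$; the right edge is symmetric. Here
$$\psi_k=\chi\big(1-2\Delta F+2\chi_1\E\lfloor\Delta F+\delta\varsigma\rfloor\big).$$
Differentiating $\chi$ restricts the sum to $k\asymp D$ and gives $O(1/D)$. Differentiating $\Delta F$ gives zero unless $D\asymp\theta^{1/3}$, and then it gives $O(\sum_{k\lesssim\theta^{1/3}}(\theta k)^{-1/2})=O(1/D)$. On the support of $\chi_1$ we have $\Delta F/\delta\asymp\sqrt k$. So the last term has derivative $O(\theta^{-1/3}k^{-10})$.

{\bf Step 2: The range $|\xi|>X$.}
For inactive $\alpha$ the claim is \eqref{eq:o1}. For active $\alpha$, let $f$ equal $\phi'-\mu$ plus a constant on $[-R_1,R_1]$, with the constant chosen so that $\int f=-2m_0$. Since $\int\phi'=0$, this constant is $O(1/R)$ by \eqref{eq:o3}. The bound on $f_{\rm top}$ and the second line of \eqref{eq:f} follow from \eqref{eq:o2}, \eqref{eq:o3} and \eqref{eq:mu}.

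{\bf Step 3: The range $|\xi|\le X$.}
Up to $O(\Lambda^{-200})$, the function $\mu$ equals $q\ell\,\partial_x\sum_{k\in q\mathbb N,\,k\le\kappa\ell}\int J\,dm$. Split both this expression and \eqref{eq:Phia} with the weights $\beta(\sk/\kappa)$ and $1-\beta(\sk/\kappa)$.

With the first weight, the difference is
$$q\ell\Big(\sum_{m\in q\mathbb N}\int dk-\sum_{k\in q\mathbb N}\int dm\Big)\eta(m/k)\beta(\sk/\kappa)\,\partial_xJ.$$
Here $|\partial_xJ|\lesssim1/L$, and the phase has derivatives $O(\kappa X/q)$ in both $k$ and $m$. Apply Poisson summation on a dyadic piece. Each of the two terms equals $q^{-1}\iint dk\,dm$ up to $O\big(\frac{KM}{qL}(1+M/q)^{-2}\big)$. Summing over $M$ and over $K\lesssim\kappa\ell$ shows that the difference is $O(\kappa)$.

With the second weight we have $k\ge\kappa\ell/2$, so $m<k/2$ and only the second half of \eqref{eq:Phia} is present. Summing its Fourier series, its contribution to $\phi'$ is
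$$\int_{\mathbb R}(1-\beta(v/\kappa))\,W\chi\,\E B'\big(\hat Q(\xi+v)-\hat Q(\xi)+q\delta\varsigma\big)\frac{dv}{v^2}.$$
The range $|v|\ge R^{1/100}$ is negligible. Otherwise the argument is $\xi v+v^2/2+O(R^{-1/3}(1+|\varsigma|))$. Also $\|\xi v+v^2/2\|\ge R^{-1/4}$ outside a set of $v$ of measure $O(R^{-1/8})$. So, up to $O(\kappa)$, we may replace $W\chi\,\E B'(\cdots)$ by $B'(\xi v+v^2/2)$.

In the same way, the contribution to $\mu$ is a Riemann sum of mesh $1/R$ for the same integral over $|v|\le\kappa$, with $\sgn$ in place of $B'$. Since $B'(u)-\sgn u=-2u$ for $|u|<1$, the range $|v|\le\kappa$ contributes $O(\kappa)$ to the difference. This gives the first line of \eqref{eq:f}.
\end{proof}

\section{Global optimizers}\label{sec:global}

Let $\Sigma=\sum_{\alpha\text{ active}}q^{-2}P(t_\alpha)$. We show that the minimum of $2\Psi+N$ over partitions of $N$ is $2\mathfrak d\theta-\Sigma+O(\log N)$.

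For $\alpha\in\mathcal F$ consider the intervals $I=[x_\alpha-K,x_\alpha+K]$, where $K=2^j\ell\le16c_1D(x_\alpha)$ and $j\ge2$. All pairs in such an interval have $\chi=\chi_1=1$. Give $I$ the weight
$$\varepsilon_I=\min\big((K/T)^{1/4},(T/K)^{10}\big).$$
Write $\osc_I$ for the mean oscillation on the middle half of $I$. Decomposing $f_{\rm top}$ into pieces of mean zero, as in Lemma \ref{lem:res}, gives for every function $u$
\begin{equation}\label{eq:top}
\Big|\int f_{\rm top}\,u\,d\xi\Big|\lesssim\sum_{I:\,K\gtrsim T}\frac{\varepsilon_I}{1+K/T}\osc_Iu.
\end{equation}

\begin{lem}\label{lem:share}
The sum of $\varepsilon_I1_I$ over all intervals of one dyadic size is $O(1)$. For a pair $(x,y)$ let $S=\sum_{I\ni x,y}\varepsilon_I(k/K)^2$. Then $S\lesssim1$. In the local coordinates of any active fraction, with $\rho=\max(1,|\xi|,|\xi'|)$, we have $S\lesssim(\rho^2/(\sk R))^{1/4}$, and $S\lesssim\sk^2$ if $\rho\le3X$.
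\end{lem}

\begin{proof}
Fix a point and a size $K$. By \eqref{eq:sep}, there are $O(1+1/j)$ intervals of this size that contain the point and have $T'\asymp jK$. Their total weight is $O(\min(j^9,j^{-1/4}))$. Summing over dyadic $j$, and then over $K\ge k/2$, gives the first two claims.

For intervals of a fraction $\alpha'\ne\alpha$, \eqref{eq:sep} forces $j\lesssim(K+\rho\ell)^2/(KT)\lesssim\frac Kk\cdot\frac{\rho^2}{\sk R}$. For intervals of $\alpha$, the ratio $K/T$ obeys the same bound. This gives the third claim. If $\rho\le3X$, then \eqref{eq:sep} shows that every interval containing the pair has $K\ge\ell$, which gives the last.
\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
Let $H:\Z\to\Z$ have increments bounded by $2$, and suppose $H(n)\ge n_+$, with equality for $|n|\ge2N$. Then $2\Psi(H)+N\ge2\mathfrak d\theta-\Sigma-C\log N$.
\end{prop}

We extend $H$ by $H(x)=H(\lfloor x\rfloor)$ and put $h=H-F$. Given $\alpha\in\mathcal F$, let $e(x)=H(x)-\alpha\lfloor x\rfloor$ and $\tilde h=h+\alpha\{x\}$. A bar denotes the average of the $q$ translates by $-\frac{q-1}2,\dots,\frac{q-1}2$. After adding a constant, $U=q\bar e$ is integer valued. Let $\mathcal K$ be the compactly supported kernel with $u-\bar u=q^2(\mathcal K*u)''$ for all $u$. Then $\|\mathcal K\|_1\lesssim1$. Finally, set
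$$\Gamma_I=K^{-2}\sum_k\int_{x,x+k\in I}\E g(\Delta H,\hat u)\,dx,\qquad A_\alpha=\sum_{m=1}^{q-1}\frac q{m\,(q\|m\alpha\|)^2}.$$

\begin{lem}\label{lem:coer}
For each interval $I$ of $\alpha$,
$$\osc_I\big(q\bar{\tilde h}\big)\lesssim q\Gamma_I^{1/2}+1+K/T,\qquad\osc_I(q\mathcal K*\tilde h)\lesssim q\Gamma_I^{1/2}+1+K/T+A_\alpha.$$
Moreover, $\sum_{\mathcal F}q^{-2}R^{-1/4}A_\alpha\lesssim\log N$.
\end{lem}

\begin{proof}
Choose a coset $\Z+\upsilon$ on which the sum of $\E g$ over the pairs in $I$ is at most $K^2\Gamma_I$. Let $\delta_0=C\sqrt{K/L}=Cq^{-1}\sqrt{K/T}$, so that $|\delta\varsigma|\le\delta_0$ with probability at least $\frac12$. Summing over the points of the coset in $I$, put
$$N_+(\tau)=\sum(H-\lfloor F+\tau+\delta_0\rfloor)_+,\qquad N_-(\tau)=\sum(\lfloor F+\tau\rfloor-H)_+.$$
Suppose one point contributes $i\ge1$ to $N_+$ and another contributes $j\ge1$ to $N_-$. Their pair then has $g\ge(i+j)(i+j-1)\ge ij$ whenever $|\delta\varsigma|\le\delta_0$. So $N_+N_-\le2K^2\Gamma_I$ for all $\tau$. Since $N_+$ decreases to $0$, there is $\tau$ for which both $N_+(\tau)$ and $N_-(\tau-\delta_0)$ are $O(K\Gamma_I^{1/2})$.

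On a block of $O(q)$ consecutive integers, $F(x)-\alpha x$ varies by $O(K/(qT))$. Also $an$ runs through all residues modulo $q$ as $n$ runs through $q$ consecutive integers. It follows that there is a constant $c_I$ such that, on each block,
$$\tilde h(x)=c_I+\tfrac12B'\big((a\lfloor x\rfloor+j)/q\big)+\text{error}.$$
Here $j$ is an integer depending on the block, and the mean absolute error over $I$ is $O(\Gamma_I^{1/2}+(1+K/T)/q)$.

The sawtooth has mean $O(1/q)$, which gives the first bound. Its other Fourier coefficients on $\Z/q\Z$ are $O(1/|m|)$ for $|m|\le q/2$. Two summations by parts show that $\mathcal K$ damps the $m$th mode by $O((q\|m\alpha\|)^{-2})$. This gives the second bound.

For the last claim, fix $m$ and write $r=am-jq$, where $j$ is the integer nearest to $m\alpha$. We bound $\sum_{\alpha:\,q>m}q^{-1}R^{-1/4}r^{-2}$. The terms with $j\in\{0,m\}$ have $|r|=m\min(a,q-a)$, and they give $O(m^{-2}\log N)$.

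For $0<j<m$ we have $\sin\pi\alpha\asymp\sin(\pi j/m)$. So $R^{-1/4}\asymp(q/q_j)^{3/8}$ and $q\lesssim q_j$, for some number $q_j$. The integer $r$ is a nonzero multiple of $n=\gcd(j,m)$, and it determines $q$ modulo $m/n$. Thus the sum over $q$ is $O(n/(mr^2))$, and the sum over $r$ and $j$ is $O(1)$. Summing against $1/m$ finishes the proof.
\end{proof}

The next inequality converts the lattice problem into the local one without loss.

\begin{lem}\label{lem:block}
Let $J,J'$ be blocks of $q$ consecutive integers, and let $\Delta U=\sum_{J'}e-\sum_Je$. For every real $u$,
$$\sum_{n\in J,\,n'\in J'}g\big(H(n')-H(n),\,\alpha(n'-n)+u/q\big)\ge g(\Delta U,u).$$
\end{lem}

\begin{proof}
Use the first formula in \eqref{eq:g}. On each block, $qe$ takes $q$ distinct integer values, so its variance is at least $(q^2-1)/12$. Hence
$$\sum\big(e(n')-e(n)-u/q\big)^2\ge(\Delta U-u)^2+\frac{q^2-1}6.$$
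By the multiplication formulas for Bernoulli polynomials, the terms with $B$ sum to $\frac{q^2-1}6+B(u)$, and the terms with $B'$ sum to $B'(u)(\Delta U-u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Average Lemma \ref{lem:exp} over $\upsilon$, and apply Lemmas \ref{lem:lin} and \ref{lem:force}. Replacing $h$ by $h^\circ$ in $\bS[\psi_k\Delta h]$ costs $O(\sum kw_k)$. We get
\begin{equation}\label{eq:start}
\begin{split}
2\Psi+N\ge{}&2\mathfrak d\theta+\Gamma(H)-\sum_{\mathcal F}q^{-2}\int\phi'\,qh\,d\xi\\
&+\Big(\bS[(1-\chi)(\Delta h)^2]+2\int V_0h^\circ-C\int\frac{|h^\circ|}D\Big)-C\log N.
\end{split}
\end{equation}

{\bf Step 1: The edges.}
For $|y|\ge2\theta$ we have $h^\circ(y)\ge0$. For $|y|\ge2\theta+A\theta^{1/3}$, the product $V_0D$ exceeds any given constant once $A$ is large. For any other $x$, move away from the origin by an integer $k\in[A'D(x),2A'D(x)]$, where $A'$ is much larger than $A$. We reach a point $y$ of the first kind, and the pair has $\chi=0$.

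Average the inequality $|h^\circ(x)|\le1+|\Delta h|+h^\circ(y)$ over $k$, and integrate it against $dx/D(x)$. The last term gives $O(\int h^\circ(y)dy/D(y))$, with a constant independent of $A$ and $A'$, so it is absorbed by $\int V_0h^\circ$. For each $k$, the pairs used have measure $O(k)$. By the Cauchy--Schwarz inequality the middle term gives $O\big((\bS[(1-\chi)(\Delta h)^2]\log N)^{1/2}\big)$. So the parenthesis in \eqref{eq:start} is at least $-C\log N$.

{\bf Step 2: Sharing $\Gamma$.}
Reserve the amount $c\sum_I\varepsilon_I\Gamma_I$ from $\Gamma(H)$. Since $w_k\ge k^{-2}$, each pair keeps at least the fraction $1-cS$ of its weight. To an active $\alpha$ we assign two kinds of pairs:
\begin{itemize}
\item \emph{short} pairs, which have $k\in q\mathbb N$, $\sk\le\kappa$ and midpoint in $[-2X,2X]$;
\item \emph{long} pairs, which have $\sk>\kappa$ and lie within $2/R$ of $\cA$.
\end{itemize}
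By Lemma \ref{lem:share}, if $c$ is small, these keep the fractions $1-\sk^2$ and $1-C(\rho/R)^{1/5}$ respectively.

No pair is assigned to two fractions $\alpha,\alpha'$. Indeed, suppose $T\ge T'$. By \eqref{eq:sep}, in the coordinates of $\alpha$ both points lie beyond $3X$ and $\rho\ell\gtrsim\sqrt{TT'}$. Then $\rho\Lambda_\rho^{-20}\lesssim\sk\lesssim\epsilon T'/\ell\lesssim\epsilon\rho^2/R$, which is impossible for small $\epsilon$.

{\bf Step 3: Long pairs.}
Take $(\xi,\xi')\in\cA$ with $\sk\ge\kappa+2/R$, and consider the two blocks that define $U(\xi)$ and $U(\xi')$. For the pairs joining these blocks,
$$q\hat u-ak=\Delta Q+O\big(\sqrt{\rho/R}\,(1+|\varsigma|)\big).$$
If $\|\Delta Q\|\ge(\rho/R)^{1/4}$, then $\lfloor\hat u\rfloor=\lfloor\alpha k+\Delta Q/q\rfloor$ with probability $1-O(\rho/R)$. So Lemma \ref{lem:block} applies. Each pair of integers lies in $q^2$ pairs of blocks. Hence the long pairs contribute at least $q^{-2}\iint_\cA\varpi\,g(\Delta U,\Delta Q)$, where
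$$\varpi=\big(1-C(\rho/R)^{1/5}\big)\,1\big[\|\Delta Q\|\ge(\rho/R)^{1/4},\ \sk\ge\kappa+2/R\big].$$
For fixed $\xi$, the set of $\xi'\in[-K,K]$ with $\|\Delta Q\|\le y$ has measure $O(Ky+\sqrt y)$. So $\varpi$ is nearly full if $\epsilon$ is small.

{\bf Step 4: Short pairs.}
Let $s$ be as in Proposition \ref{prop:local}. Keep only the term $j=k\alpha$ in the last formula of \eqref{eq:g}. Since $|s|\le1$, this gives $\E g\ge(s-s_i)(\Delta H-k\alpha)$. Multiplying by the cutoff gives $\E g\ge(s-\tilde s_i)(\Delta H-k\alpha)$. Put $\tilde\mu=\sum_i\mathsf c_i\av_\sk s'=m_0s'+O(\kappa\Lambda)$. The short pairs contribute at least $-q^{-2}\int(\tilde\mu-\mu)(qh+\hat Q)$.

Add the linear term of $\alpha$ from \eqref{eq:start}, and use $\int\mu\hat Q=O(1)$. The result is at least $q^{-2}$ times
$$-\int f^*\,qh-\int\tilde\mu\,Q-C,\qquad f^*=\phi'-\mu+\tilde\mu=f+\tilde\mu+f_{\rm top}.$$
For inactive $\alpha$ we use the same notation with $\tilde\mu=0$.

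{\bf Step 5: Averaging over blocks.}
We have $\int f^*=0$. By \eqref{eq:o1}, \eqref{eq:o3} and \eqref{eq:mu}, the function $f^*$ and its first two derivatives are
$$O\big(R^{5/3}(1+|\xi|)^{-1}(1+|\xi|/R)^{-20}\big).$$
Two integrations by parts show that replacing $h$ by $\tilde h$ costs $O(q\ell^{-2}\|(f^*)''\|_1)=O(1)$. Next, $\int f^*(\tilde h-\bar{\tilde h})=R^{-2}\int(f^*)''\,\mathcal K*\tilde h$. Split $f^*$ by a smooth dyadic partition of unity and apply Lemma \ref{lem:coer} to each part. Treat $f_{\rm top}$ by \eqref{eq:top} and the same lemma.

On $[-R_1,R_1]$ we have $q\bar{\tilde h}=U-Q+\text{const}+O(R^{-1/2})$. Therefore
$$\Big|\int f^*qh-\int(f+\tilde\mu)(U-Q)\Big|\lesssim1+R^{-1/4}A_\alpha+\sum_I\varepsilon_I\,q\Gamma_I^{1/2},$$
where $I$ runs over the intervals of $\alpha$. After multiplication by $q^{-2}$, the last sum is absorbed by the reserve of Step 2, at a cost $O(q^{-2})$.

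For active $\alpha$, what remains is $q^{-2}\cJ_\varpi(U)$, with $f$ replaced by $f+\tilde\mu-m_0s'$. This function still satisfies \eqref{eq:f}. Proposition \ref{prop:local}(1) and the last claim of Lemma \ref{lem:coer} finish the proof.
\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
There is a partition of $N$ with $2\Psi(H)+N\le2\mathfrak d\theta-\Sigma+C\log N$.
\end{prop}

We first build a real valued competitor. For active $\alpha$ let $h_\alpha(x)=u_*(\xi)/q$. It is supported on $|x-x_\alpha|\le\epsilon T/2$, and by \eqref{eq:ustar},
\begin{equation}\label{eq:ha}
\|h_\alpha\|_2^2\lesssim T/q^2,\qquad|h_\alpha'|\lesssim q^{-2}\Lambda^2/R.
\end{equation}
By \eqref{eq:sep}, the supports have bounded overlap when $q$ ranges over one dyadic block. To measure the influence of the larger perturbations on $\alpha$, set
$$E_\alpha=1+qT\sum_{\alpha'\ne\alpha,\ T'\ge T}\ \sup_{|x-x_\alpha|\le2\epsilon T}|h_{\alpha'}'|.$$

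The supremum is $O\big(\log^2(2T'/T)/(q'|x_\alpha-x_{\alpha'}|)\big)$. For fixed $\alpha'$ and a fixed dyadic size of $T$, \eqref{eq:sep} gives $\sum_\alpha T^2|x_\alpha-x_{\alpha'}|^{-2}\lesssim(T/T')^{1/2}$. The Cauchy--Schwarz inequality with weights $(T'/T)^{1/4}$ then gives
\begin{equation}\label{eq:E}
\sum_\alpha q^{-2}E_\alpha^2\lesssim\log N.
\end{equation}
We \emph{retain} an active $\alpha$ if $E_\alpha\le R^{1/2}$. Otherwise $P(t_\alpha)\lesssim E_\alpha^2$, so the discarded fractions contribute $O(\log N)$ to $\Sigma$.

\begin{lem}\label{lem:trial}
Let $j=O(1)$, $h=j\beta(x/\theta)+\sum_{\alpha\text{ retained}}h_\alpha$ and $G=F+h$. Then $0\le G'\le1$, $\int h^2/D\lesssim\log N$, and
$$\bS\big[(\Delta h)^2+B(\Delta G)\big]\le2\mathfrak d\theta-\Sigma+C\log N.$$
\end{lem}

\begin{proof}
On the support of $h_\alpha$ we have $\min(F',1-F')\gtrsim1/q$. The first two claims follow by summing \eqref{eq:ha} over dyadic blocks of $q$. The part of $\bS$ with weight $1-\chi$ is $O(\int h^2/D+\sum kw_k)$, because for each $k$ the pairs with $\chi<1$ and $B(\Delta G)\ne0$ have measure $O(k)$. By Lemma \ref{lem:lin}, it remains to bound $\Gamma(G)-\int\Phi'h$.

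In the coordinates of a retained $\alpha$, write $qh=u_*+v_1+v_2$. Here $v_2$ comes from the fractions with $T'<T$, and $v_1$ from all other terms. For an active $\alpha$ that is not retained, omit $u_*$. A fraction contributing to $v_2$ on $[-\rho,\rho]$ has $q'\gtrsim qR/\rho$, by \eqref{eq:sep}. So for $1\le\rho\le2R_1$ we have, on $[-\rho,\rho]$,
\begin{equation}\label{eq:v}
|v_1'|\lesssim E_\alpha/R,\qquad|v_2'|\lesssim\rho^2/R,\qquad\frac1\rho\int_{-\rho}^\rho v_2^2\lesssim(\rho/R)^2.
\end{equation}

{\bf Step 1: The linear term.}
Apply Lemma \ref{lem:force}. The remainder contributes $O(\int|h|/D)=O(\log N)$.

For the terms $f_{\rm top}$ use \eqref{eq:top}, in which $1/q\lesssim\sqrt{K/L}$. Fix $\alpha'$ and a size $K$. By Lemma \ref{lem:share} and \eqref{eq:ustar}, the sum of $\varepsilon_I\osc_Ih_{\alpha'}$ over the intervals of this size is $O(\log^3(2T'/K)/q')$ if $K\le T'$, and $O(T'/(Kq'))$ otherwise. Multiplying by $\sqrt{K/L'}$ and summing over $K$ gives $O(q'^{-2})$. In the same way $j\beta(x/\theta)$ contributes $O(1)$.

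The function $f+\mu$ has mean zero, has $L^1$ norm at most $\Lambda^C$, and is $O(1/|\xi|)$ for $|\xi|>X$. So \eqref{eq:v} gives $\int(f+\mu)(v_1+v_2)=O(E_\alpha)$. By \eqref{eq:mu} and \eqref{eq:ustar}, $\int\mu u_*=2m_0U_*(0)+O(1)$. Therefore
\begin{equation}\label{eq:linup}
-\int\Phi'h=\sum_{\alpha\text{ retained}}q^{-2}\Big(-\int fu_*-m_0\int s'U_*\Big)+O(\log N).
\end{equation}

{\bf Step 2: Pairs in $\cA$ for a retained $\alpha$.}
The last formula in \eqref{eq:g} gives
$$\frac1q\sum_{i=0}^{q-1}g\Big(\frac{i+v}q,\frac{i+u}q\Big)=q^{-2}g(v,u).$$
The same holds separately for its two sums, each of which is monotone in both arguments. Fix $\xi$, let $k$ run through a block of $q$ consecutive integers, and let $\xi'$ be any point of the corresponding interval. Then $q\Delta G-ak=\Delta U_*+O(e_1)$ and $q\hat u-ak=\Delta Q+O(e_2)$, where
$$e_1=E_\alpha\sqrt{\rho/R}+|v_2(\xi)|+|v_2(\xi')|,\qquad e_2=\sqrt{\rho/R}\,(1+|\varsigma|).$$
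Hence $q^2$ times the mean of $g$ over the block is at most
$$g(\Delta U_*,\Delta Q)+C\big(\Lambda_\xi^2+\Lambda_{\xi'}^2+e_1+e_2\big)\big(e_1+e_2+1[\|\Delta Q\|\le Ce_2]\big).$$
On the shell of scale $\rho$ we have $\sk\ge\rho\Lambda_\rho^{-C}$. By \eqref{eq:v}, the error integrates to $O(E_\alpha^2\Lambda_\rho^C(\rho/R)^{1/4})$ on that shell. This bound also covers the replacement of $w_k$ by $k^{-2}$ and the incomplete blocks. So these pairs contribute at most
$$q^{-2}\Big(\iint_\cA g(\Delta U_*,\Delta Q)+CE_\alpha^2\Big).$$

{\bf Step 3: Pairs with $\sk\le\kappa$ and $\min(|\xi|,|\xi'|)\le X$ for a retained $\alpha$.}
Here $q\Delta G-ak=\Delta U_*+O(\sk R^{-1/3})$, and both $\Delta G$ and $\Delta F$ lie within $1/(4q)$ of $k\alpha$. The event $|\delta\varsigma|\ge1/(4q)$ is covered by \eqref{eq:gN} and \eqref{eq:smooth}. Off this event, $g=0$ unless $k=qi$ and the numbers $\Delta G$, $\hat u$ lie on opposite sides of $k\alpha$. In that case $g=2|\Delta G-k\alpha|$.

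If $\Delta U_*\ne0$, then $|\xi|\gtrsim\sqrt\Lambda$ and $\Delta U_*$ has the sign of $\Delta F-k\alpha$. For $\hat u-k\alpha$ to have the opposite sign we need $|\varsigma|\gtrsim|\xi|$. The contribution is therefore at most
$$Cq^{-2}\sum_{i\le\kappa R}\frac1i\Big(XR^{-1/3}+\int_{|\xi|\gtrsim\sqrt\Lambda}\frac{\Lambda^2+|\xi|}{|\xi|^{20}}d\xi\Big)\lesssim q^{-2}.$$

{\bf Step 4: All other pairs.}
For a given pair, only $O(1)$ fractions with $T$ of a given dyadic size have $\Delta h_\alpha\ne0$. Hence
$$|\Delta h|\lesssim\delta+\max_\alpha r_\alpha,\qquad r_\alpha=|\Delta h_\alpha|\,(1+|\log(k/T)|)^2.$$
By \eqref{eq:gN} and \eqref{eq:smooth}, it suffices to prove that $\bS[\cN(\Delta F;Cr_\alpha)]\lesssim q^{-2}$ on these pairs. There are two cases.

In the first case, one point has $|\xi|\le R_1/2$ and the other has $|\xi'|>R_1$. Fix the latter. Over a block of $q$ integer translates of the former, the values of $F$ modulo $1$ lie within $O(1/q)$ of an equally spaced set. So the mean of $\cN$ over the block is $O(q^{-2}\Lambda_\xi^4\log^4(2+k/T))$. Integrating over $x$ and summing over $k\gtrsim T$ gives $O(q^{-2})$.

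In the second case, both points lie beyond $X$ and $\sk\le\rho\Lambda_\rho^{-20}$. Fix the dyadic sizes of $\rho$ and $k$. Then $Cr_\alpha\le r/q$ for some $r\asymp\Lambda_\rho^4(\sk/\rho)^{3/4}$, and $r\le\frac12$ if $\epsilon$ is small. We count the $(n,k)$ for which $|\Delta F-n|\le Cr_\alpha$ can occur.

The level $n=k\alpha$ does not occur, since for it $\sk\ge1/R$ and $q|\Delta F-n|\asymp\sk\rho$, while $qr_\alpha\lesssim\Lambda^4\sk/\rho$. Hence $0<|nq-ak|\lesssim\sk\rho$. This forces $k\gtrsim q$, and it leaves $O(\sk\rho\cdot k/q)$ choices of $(n,k)$. Each choice contributes $O(k^{-2}(r/q)^2L/k)$. The total is
$$O(q^{-2}r^2\rho/\sk)=O\big(q^{-2}\Lambda_\rho^8(\sk/\rho)^{1/2}\big),$$
and the sum over dyadic $\sk$ and $\rho$ is $O(q^{-2})$.

Now combine \eqref{eq:linup}, Steps 2--4, \eqref{eq:E} and Proposition \ref{prop:local}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
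Let $C_0$ be a large integer. For integers $|j|\le C_0$, let $G_j$ be the function of Lemma \ref{lem:trial}. Take $\upsilon,\tau$ independent and uniform on $[0,1)$, and put $H_j(n)=\lfloor G_j(n+\upsilon)+\tau\rfloor$. After a common translation, these are the height functions of an increasing chain of partitions. By \eqref{eq:LS} and \eqref{eq:ha}, their sizes are $N+j\theta\int\beta+O(\theta)$. So $N$ lies between the first size and the last.

For a pair in $\Z+\upsilon$, the mean over $\tau$ of $(\Delta\lfloor G_j+\tau\rfloor-\Delta F)^2$ is $(\Delta G_j-\Delta F)^2+B(\Delta G_j)$. The term with $V$ in Lemma \ref{lem:exp} is $O(\log N)$, because $h^\circ$ vanishes for $|x|\ge2\theta$. Write
$$\mathcal X(H)=2\Psi(H)+N-2\mathfrak d\theta+\Sigma.$$
Then $\E\mathcal X(H_j)\le C\log N$ by Lemma \ref{lem:trial}, while $\mathcal X\ge-C\log N$ by Proposition \ref{prop:lower}. So we can fix $\upsilon,\tau$ such that $\mathcal X(H_j)\le C\log N$ for all $j$.

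Choose consecutive members $H$ and $H+u$ of the translated chain whose sizes enclose $N$. The function $u$ takes values in $\{0,1\}$, so the skew diagram between them has at most one cell on each diagonal. Add its cells row by row, from left to right, until the size is $N$. This gives a partition with height function $H+u1_J$, where $J$ is a union of two intervals. By Lemma \ref{lem:exp},
$$\mathcal X(H+u1_J)+\mathcal X(H+u1_{J^c})\le\mathcal X(H)+\mathcal X(H+u)+2\sum_{n\in J,\,n'\notin J}w_{|n-n'|}u(n)u(n')+C\log N.$$
The right side is at most $C\log N$. Proposition \ref{prop:lower} applies to $H+u1_{J^c}$, so $\mathcal X(H+u1_J)\le C\log N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{eq:hook} and Propositions \ref{prop:lower} and \ref{prop:upper},
\begin{equation}\label{eq:final}
\log\frac{d_N}{\sqrt{N!}}=-\mathfrak d\sqrt N+\frac\Sigma2+O(\log N).
\end{equation}
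It remains to evaluate $\Sigma$. Let $\mathcal P$ be a smooth function that vanishes on $(-\infty,1]$ and satisfies $\mathcal P(s+\log s)=P(s)$ for $s\ge2$. Then $|\mathcal P^{(n)}(y)|\lesssim(1+y_+)^{3-n}$ for $n\le3$.

Let $t$ be as in the theorem, and let $y_0=t+\log t=\log(\pi e^{2\gamma}\theta)$. By \eqref{eq:Z},
$$t_\alpha+\log t_\alpha=y_0-3\log q+\nu_\alpha+O(\kappa),\qquad\nu_\alpha=\log(2\sin\pi\alpha)+2\omega_q.$$
So, up to $O(\log N)$, $\Sigma$ is the sum of $q^{-2}\mathcal P(y_0-3\log q+\nu_\alpha)$ over all reduced fractions in $(0,1)$ with $q\le N$.

Let $\Lambda_{\rm vM}$ be the von Mangoldt function. Summing over reduced residues $a$, and using M\"obius inversion, we have
$$\sum_a\nu_\alpha=\Lambda_{\rm vM}(q)+2\varphi(q)\omega_q,\qquad\sum_a\nu_\alpha^2=\frac{\pi^2}{12}\varphi(q)+O(\sqrt q),\qquad\sum_a|\nu_\alpha|^3\lesssim q.$$
Next, $\sum_{\log q\le v}\varphi(q)q^{-2}=\frac6{\pi^2}v+a_0+E(v)$ with $E(v)=O(e^{-v/2})$. The Dirichlet series $\zeta(1+s)/\zeta(2+s)$ shows that $\int_0^\infty E=a_1$. Partial summation gives
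$$\sum_{q\ge2}\frac{\varphi(q)}{q^2}\mathcal P(y_0-3\log q)=\frac2{\pi^2}\int_0^{y_0}\mathcal P+(a_0-1)\mathcal P(y_0)+3a_1\mathcal P'(y_0)+O(\log N).$$
Expanding to second order in $\nu_\alpha$, we conclude that
$$\Sigma=\frac2{\pi^2}\int_0^{y_0}\mathcal P+(a_0-1)\mathcal P(y_0)+\Big(3a_1-\frac{\zeta'(2)}{\zeta(2)}+2\sum_{q\ge2}\frac{\varphi(q)\omega_q}{q^2}+\frac1{12}\Big)\mathcal P'(y_0)+O(\log N).$$
Finally, up to $O(t)$ we have $\mathcal P(y_0)=\frac{t^3}{24\pi^2}+\frac{3t^2}{16\pi^2}$, $\mathcal P'(y_0)=\frac{t^2}{8\pi^2}$, and
$$\int_0^{y_0}\mathcal P=\int_2^tP(s)\Big(1+\frac1s\Big)ds=\frac{t^4}{96\pi^2}+\frac{11t^3}{144\pi^2}+\Big(\frac7{32\pi^2}+\frac1{16}\Big)t^2+\frac{t\log t}{12}.$$
Substituting into \eqref{eq:final} gives \eqref{eq:main}. \qed

\end{document}
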